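\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\allowdisplaybreaks \numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

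\begin{document}

\title{Counting triply periodic minimal surfaces by area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed immersed minimal surface of genus $g\geq 3$ in a flat 3-torus $T$ is given by a theta-characteristic with two sections, subject to a condition on the real periods. Every $T$ is known to contain infinitely many such surfaces. We prove that the number of those with area at most $A$ is asymptotic to $v_gA^{3g}/\vol(T)^{2g}$, where $v_g$ is the volume of a moduli space, which we show to be finite and positive. In a fixed regular homotopy class the number is asymptotic to a constant times $A^{3g-3}$, and the constant depends on the homology class through an explicit Euler product. In both cases almost all the surfaces are isolated, and they equidistribute towards a measure which does not depend on $T$.
\end{abstract}

\maketitle

\section{Introduction}

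Triply periodic minimal surfaces are governed by an algebraic datum, a theta-characteristic with two sections, and by an arithmetic one, a lattice of periods. Let $T=\R^3/\Lambda$ be a flat torus, and let $\Sigma$ be a closed connected oriented surface of genus $g\geq3$. A \emph{minimal surface of genus $g$ in $T$} is a minimal immersion $f\colon\Sigma\to T$ without branch points, taken up to translations of $T$ and orientation preserving diffeomorphisms of $\Sigma$.

Let $\cP_g$ be the moduli space of pairs $(C,\omega)$, where $C$ is a smooth curve of genus $g$ and $\omega=(\omega_1,\omega_2,\omega_3)$ is a triple of holomorphic 1-forms without common zeros such that $\omega\cdot\omega=\sum\omega_j^2=0$. The multivalued map $\Re\int\omega$ is a minimal immersion, so each pair has an area. It also has a theta-characteristic, whose parity splits $\cP_g$ into $\cP_g^{\rm even}$ and $\cP_g^{\rm odd}$. By the Weierstrass representation, the minimal surfaces in $T$ form the subset $\cP_g(T)\subset\cP_g$ where the periods of $\Re\omega$ belong to $\Lambda$.

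Meeks \cite{Me} proved that $\cP_3(T)$ is infinite for every $T$. Pirola \cite{Pi} obtained infinitely many even surfaces in every genus $g\geq 3$, and Bastianelli and Pirola \cite{BP} used subcanonical points to obtain odd ones for $g\geq6$. The last two papers also contain density theorems for the underlying curves in the loci $\cM_g^r$ of curves with a theta-characteristic having at least $r+1$ sections and the parity of $r+1$, for $r=1,2$. Embedded examples of higher genus and large area are due to Traizet \cite{Tr}.

These results lead one to ask how many minimal surfaces a given torus contains, and how they are distributed in moduli. In this paper we answer both questions asymptotically. Counting theorems are known for essential surfaces in negatively curved 3-manifolds \cite{KM,CMN}. The closest result to ours is that of Lowe, Marques and Neves \cite{LMN}, who count $\pi_1$-injective minimal Lagrangians of fixed genus in a product of hyperbolic surfaces. Our surfaces, by contrast, are all compressible and unstable, and one homotopy class contains infinitely many of them. To our knowledge, not even the order of growth of their number was known.

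\smallskip
A symplectic basis $\alpha_i,\beta_i$ of $H_1(C,\Z)$ defines locally on $\cP_g$ the \emph{period map}
\[
\Phi(C,\omega)=h=(a,b)\in(\R^3)^g\times(\R^3)^g,\qquad a_i=\Re\int_{\alpha_i}\omega,\quad b_i=\Re\int_{\beta_i}\omega .
\]
The vector
\[
\mu(h)=\sum_{i=1}^g a_i\times b_i\in\R^3
\]
does not depend on the basis. For a surface in $T$ it is the homology class in $H_2(T,\R)=\R^3$. We call a pair \emph{balanced} if $\mu(\Phi(C,\omega))=0$. The Lebesgue measure $dh$ on $\R^{6g}$ and the measure $d\lambda=\delta(\mu(h))\,dh$ on the cone $\{\mu=0\}$ are invariant under $\Sp(2g,\Z)$. Hence they pull back to positive measures $\nu=|\Phi^*dh|$ on $\cP_g$ and $\nu^0=|\Phi^*d\lambda|$ on the balanced locus. We set
\[
v_g=\nu\{\Area\leq1\},\qquad w_g^\epsilon=\nu^0\big(\cP_g^\epsilon\cap\{\Area\leq1\}\big),\quad \epsilon\in\{{\rm even},{\rm odd}\}.
\]

A priori, minimal surfaces may move in families inside a fixed torus. We count each family once, and define $\cN_g(T,A)$ as the number of connected components of $\cP_g(T)\cap\{\Area\leq A\}$.

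\begin{theorem}\label{thm:all}
Let $g\geq3$. Then $0<v_g<\infty$, and for every flat 3-torus $T$,
\[
\cN_g(T,A)\sim \frac{v_g}{\vol(T)^{2g}}\,A^{3g}\qquad\text{as }A\to\infty .
\]
All but $o(A^{3g})$ of the components are isolated points of $\cP_g(T)$.
\end{theorem}

We then fix the topology of the immersion. Let $f\colon\Sigma\to T$ be any immersion. It has a homology class $\kappa\in H_2(T,\Z)$ and a spin structure $q_f$. Let $\cN(f,A)$ be the number of components as above whose members are regularly homotopic to $f$ after a reparametrization. If $f_*\colon H_1(\Sigma,\Z)\to\Lambda$ has rank less than 3, there are none, by the maximum principle. Otherwise we may replace $T$ by a finite cover and assume that $f_*$ is onto.

Among the spin structures on $\Sigma$ with the parity of $q_f$, consider those obtained from $q_f$ by an orientation preserving diffeomorphism which preserves $f_*$. Let $\rho(f)\in(0,1]$ be their proportion. It can be computed modulo 2 (see Lemma \ref{lem:orbits}).

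\begin{theorem}\label{thm:class}
Let $g\geq3$, and let $f\colon\Sigma\to T$ be an immersion of parity $\epsilon$ and homology class $\kappa$, with $f_*$ onto. If $\epsilon$ is odd and $g\leq4$, then $\cN(f,A)=0$. In all other cases $0<w_g^\epsilon<\infty$, and
\[
\cN(f,A)\sim\frac{\rho(f)\prod_{p\mid\kappa}(1-p^{4-2g})}{\zeta(2g)\,\zeta(2g-2)}\cdot\frac{w_g^\epsilon}{\vol(T)^{2g-2}}\,A^{3g-3},
\]
where $p$ runs over the primes dividing $\kappa$ (all primes, if $\kappa=0$). All but $o(A^{3g-3})$ of the components are isolated points of $\cP_g(T)$.
\end{theorem}

The measures $\nu$ and $\nu^0$ also describe the shape of a typical surface.

\begin{theorem}\label{thm:equi}
Let $\varphi$ be a bounded continuous function on $\cP_g$, invariant under positive rescaling of $\omega$. As $A\to\infty$, the average of $\varphi$ over the isolated surfaces counted in Theorem \ref{thm:all}, respectively in a non-empty case of Theorem \ref{thm:class}, tends to
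\[
\frac1{v_g}\int_{\{\Area\leq1\}}\varphi\,d\nu,\qquad\text{respectively}\qquad\frac1{w_g^\epsilon}\int_{\cP_g^\epsilon\cap\{\Area\leq1\}}\varphi\,d\nu^0 .
\]
\end{theorem}

In particular, the density theorem for even surfaces holds within a single class.

\begin{corollary}\label{cor:dense}
For every even $f$ as in Theorem \ref{thm:class}, the conformal types of the minimal surfaces in $T$ regularly homotopic to $f$ are dense in $\cM^1_g$.
\end{corollary}

The constants $v_g$ and $w_g^\epsilon$ are analogues of the Masur--Veech volumes of strata of abelian differentials \cite{Ma,Ve}; we do not compute them. The idea of relating such a volume to integer points in period coordinates comes from the counting of square-tiled surfaces \cite{EO,Zo}. In our setting, however, $\Phi$ has critical points and is not a chart. We bound its multiplicity by o-minimality, in the spirit of \cite{BKT,BW}. The main difficulty is that surfaces of bounded area have unbounded periods near the boundary of $\cM_g$. There the equation $\omega\cdot\omega=0$ forces each long neck to be almost orthogonal to its own period, and this is just enough to prevent any escape of mass. Theorem \ref{thm:class} requires in addition a count of the integer solutions of $\sum a_i\times b_i=\kappa$, valid down to $g=3$, with bounds that are uniform in these unbounded regions.

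\smallskip
Section \ref{sec:prel} collects the facts we need on theta-characteristics and describes $\Phi$ near the boundary. In Section \ref{sec:ex} we construct, by induction on the genus, the examples which make the constants positive. Section \ref{sec:lattice} contains the lattice point estimates, and Section \ref{sec:proofs} the proofs of the results above.

\section{Preliminaries}\label{sec:prel}

\subsection*{Notation}
We write $x\lesssim y$ for $x=O(y)$, and $x\asymp y$ for $x\lesssim y\lesssim x$. The constants may depend on $g$, $T$, $\kappa$ and on the finite atlas chosen below. The dot and cross products are extended bilinearly to $\C^3$.

\emph{Definable} means definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{DM}. We use the dimension theory and the $C^1$ cell decomposition of definable sets. We also use that the members of a definable family have a bounded number of connected components \cite{vdD}.

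\subsection{Theta-characteristics and regular homotopy}
A pair $(C,\omega)\in\cP_g$ maps $C$ to the conic $\{v\cdot v=0\}\cong\mathbb{P}^1$. This is the Gauss map $G$, which we also view as the unit normal $N\colon C\to S^2$. The bundle $\cL=G^*\mathcal{O}(1)$ is a theta-characteristic, and
\[
\omega=\big(s_0^2-s_1^2,\ i(s_0^2+s_1^2),\ 2s_0s_1\big)
\]
for sections $s_0,s_1$ of $\cL$ without common zeros, unique up to a common sign \cite{KS,Pi}. Thus $h^0(\cL)\geq2$. By Clifford's theorem, $\cP_g^{\rm odd}$ is empty for $g\leq4$.

\begin{lemma}\label{lem:dim}
$\dim_\C\cP_g\leq3g$.
\end{lemma}
\begin{proof}
For $r\geq1$, the pairs $(C,\cL)$ with $h^0(\cL)=r+1$ depend on at most $3g-2r-2$ parameters \cite{Te1}. Indeed, tangent vectors to this locus annihilate the image of the Gaussian map $\bigwedge^2H^0(\cL)\to H^0(K_C^2)$ \cite{Na}. This map kills no non-zero decomposable tensor, so it has rank at least $2r-1$. The two sections add $2r+2$ parameters.
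\end{proof}

We regard spin structures as quadratic forms on $H_1(\Sigma,\F_2)$. The spin structure of a minimal immersion is $\cL$, and its Arf invariant is $h^0(\cL)$ modulo 2 \cite{At,Jo,KS}. In the next lemma we identify $\Lambda$ with $\Z^3$, and periods with homomorphisms $\Z^{2g}\to\Z^3$.

\begin{lemma}\label{lem:orbits}
{\rm(i)} The group $\Sp(2g,\F_p)$ is transitive on the surjective $h\colon\F_p^{2g}\to\F_p^3$ with $\mu(h)\equiv\kappa$. Their number is $p^{6g-3}\sigma_p$, where
\[
\sigma_p=(1-p^{-2g})(1-p^{2-2g})\cdot\begin{cases}1&\text{if }p\nmid\kappa,\\ 1-p^{4-2g}&\text{if }p\mid\kappa.\end{cases}
\]
{\rm(ii)} Two immersions with surjective periods $h,h'$ and spin structures $q,q'$ are regularly homotopic after a reparametrization if and only if $\mu(h)=\mu(h')$ and the pairs $(h\bmod2,q)$, $(h'\bmod2,q')$ lie in one orbit of $\Sp(2g,\F_2)$.
\end{lemma}
\begin{proof}
Over a field, a surjective $h$ is a triple of independent vectors in a symplectic space, and $\mu(h)$ lists their three products. Transitivity is then Witt's theorem. Choosing the vectors one at a time, we find $(p^{2g}-1)p^{2g-1}(p^{2g-2}-1)$ triples if $p\nmid\kappa$, and $(p^{2g}-1)(p^{2g-1}-p)(p^{2g-2}-p^2)$ if $p\mid\kappa$.

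By the Smale--Hirsch theorem \cite{Hi}, a regular homotopy class is determined by $(h,q)$. Every element of $\Sp(2g,\Z)$ comes from a diffeomorphism. So, if $\mu(h)=\mu(h')$, we must lift a given $\F_2$-point of the scheme $\mathcal{T}=\{\gamma\in\Sp_{2g}\mid h\circ\gamma=h'\}$ to a $\Z$-point.

Over any field, $\mu$ is a submersion at an independent triple. Every first order deformation of the triple preserving $\mu$ comes from the Lie algebra of $\Sp_{2g}$, since this only requires extending a symmetric bilinear form. Hence $\mathcal{T}$ is smooth over $\Z$. By Witt's theorem and Hensel's lemma it has a $\Q$-point, and $\Z_p$-points for all $p$, with the prescribed reduction for $p=2$. Over $\Q$ it is isomorphic to the stabilizer of $h$, which is an extension of a symplectic group by a unipotent group. Strong approximation \cite[Chapter 7]{PR} gives the $\Z$-point.
\end{proof}

\subsection{Balanced pairs}
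The group $\SO(3,\C)$ acts on $\cP_g$ through the components of $\omega$ (the Goursat transformations). For $\xi\in\R^3$, let $e^{i\xi}$ be the exponential of $v\mapsto i\xi\times v$. These elements represent the cosets in $\SO(3)\backslash\SO(3,\C)$. The following is an instance of Kempf--Ness convexity.

\begin{lemma}\label{lem:goursat}
Along the path $t\mapsto(C,e^{it\xi}\omega)$ we have
\begin{equation}\label{eq:goursat}
\frac{d}{dt}\Area=-2\,\xi\cdot\mu,\qquad \xi\cdot\frac{d\mu}{dt}\leq-|\xi|^2\Area .
\end{equation}
Thus $\mu\circ\Phi$ is a submersion on each $\SO(3,\C)$-orbit. Each such orbit contains exactly one $\SO(3)$-orbit of balanced pairs, which varies continuously.
\end{lemma}
\begin{proof}
Let $f=\Re\int\omega$ and let $x+iy$ be a local coordinate. The bilinear relations give $\mu=\int f_x\times f_y\,dx\,dy$. The variations of $f_x$ and $f_y$ are $\xi\times f_y$ and $-\xi\times f_x$. This gives the first formula and $d\mu/dt=-\int(\xi+(\xi\cdot N)N)\,dA$, which implies the second. So the area is strictly convex along the geodesics of $\SO(3)\backslash\SO(3,\C)$, with positive definite Hessian. It is proper because $\omega_1,\omega_2,\omega_3$ are linearly independent. Its unique critical point is the balanced one.
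\end{proof}

\subsection{Periods near the boundary}
We cover $\overline{\cM}_g$ by finitely many open polydiscs, each carrying a Kuranishi family defined on a neighbourhood of its closure \cite[Chapter XI]{ACG}. Consider one of them. It has coordinates $(t,u)$, with one coordinate $|t_e|<\varepsilon<1/2$ for each node $e$ of the central fibre, and the fibres contain necks $\{zz'=t_e,\ |z|,|z'|\leq1\}$. Write
\[
t_e=e^{\tau_e},\qquad|\Im\tau_e|<2\pi,\qquad \ell_e=-\Re\tau_e .
\]
The domain of $(\tau,u)$ is convex, so the homology of the fibres is trivialized over it. We choose a symplectic basis such that the vanishing cycles $\gamma_e$ lie in the span of the $\alpha_i$, and we view $\gamma_e$ as a vector of $\Z^g$. In a holomorphic frame of the Hodge bundle, a triple $\omega$ has coordinates $c\in\C^{3g}$.

On a neck we can write
\begin{equation}\label{eq:neck}
\omega=\big(r_e+z\,n_1(z)-z'n_2(z')\big)\frac{dz}z .
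\end{equation}
The vectors $r_e,n_1,n_2$ are holomorphic in all variables, including $(t,u)$, and linear in $c$, so they are $O(|c|)$. The constant Laurent coefficient of $\omega\cdot\omega$ is
\begin{equation}\label{eq:biresidue}
r_e\cdot r_e-2t_e\big(n_1(0)\cdot n_2(0)+O(|t_e||c|^2)\big).
\end{equation}
With the appropriate sign convention for intersection numbers, every cycle $\gamma$ satisfies
\begin{equation}\label{eq:periods}
\int_\gamma\omega=\sum_e\langle\gamma_e,\gamma\rangle\,\tau_e\,r_e+\Psi_\gamma(t,u)\,c ,
\end{equation}
where $\Psi_\gamma$ is single-valued and bounded, hence holomorphic near the closed polydisc. Integrating separately over the necks and over their complement, we obtain
\begin{equation}\label{eq:area}
\Area\gtrsim|c|^2+\sum_e\ell_e|r_e|^2 .
\end{equation}

Let $\cX$ be the disjoint union, over our polydiscs, of the sets of $(\tau,u,c)$ which define points of $\cP_g$. The map $\pi\colon\cX\to\cP_g$ is onto, has finite fibres, and is locally an orbifold chart. We put
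\[
m(x)=1/\#\pi^{-1}(\pi(x)).
\]
The set $\cX$ and the functions $\Phi\colon\cX\to\R^{6g}$, $\Area$ and $m$ are definable. For $\cX$ this holds because the families are proper over compact polydiscs. For $\Phi$ and $\Area$ it follows from \eqref{eq:periods} and the bilinear relations. For $m$ it holds because the space of isomorphisms between fibres of two families of stable curves is finite over the product of the bases.

Fix a finite set $\Gamma\subset\Z^g\smallsetminus\{0\}$ containing all the non-zero $\gamma_e$, the standard basis vectors, and their pairwise sums. For $\gamma\in\Gamma$ put $a(\gamma)=\sum_i\gamma_ia_i$. Given $R>0$ and $a(\gamma)\neq0$, let $\Delta_\gamma$ be the disc of radius $R^2/|a(\gamma)|$ in the plane $a(\gamma)^\perp$. Denoting by $B_R$ the ball of radius $R$, we define
\[
\cK(a)=B_R+\sum_{\gamma\in\Gamma,\ a(\gamma)\neq0}\gamma\otimes\Delta_\gamma\subset\R^g\otimes\R^3,
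\]
\[
S_R=\{(a,b)\mid |a|\leq R,\ b\in\cK(a)\}.
\]
Note that $S_R=R\,S_1$.

\begin{lemma}\label{lem:shape}
There is $R_0$ such that $\Phi(x)\in S_{R_0}$ for every $x\in\cX$ of area at most $1$.
\end{lemma}
\begin{proof}
By \eqref{eq:periods} and \eqref{eq:area} we have
\[
|a|\lesssim1,\qquad a(\gamma_e)=-2\pi\Im r_e,\qquad b=\pm\sum_e\gamma_e\otimes\ell_e\Re r_e+O(1).
\]
Fix a large constant $L$. The terms with $\ell_e|\Re r_e|\leq L$ go into the error. Consider any other term. Since \eqref{eq:biresidue} vanishes, both $|\Re r_e|^2-|\Im r_e|^2$ and $\Re r_e\cdot\Im r_e$ are $O(e^{-\ell_e})$, hence $O(\ell_e^{-2})$. Therefore $|\Im r_e|\geq|\Re r_e|/2\geq1/\ell_e$, and the component of $\ell_e\Re r_e$ along $a(\gamma_e)\neq0$ is $O(1)$. The orthogonal component is $O(1/|a(\gamma_e)|)$, because $\ell_e|r_e|^2\lesssim1$.
\end{proof}

By o-minimality, the sets $\Phi^{-1}(h)\cap\{\Area\leq1\}\subset\cX$ have at most $M$ components, for some $M$ independent of $h$. So for a bounded continuous function $\varphi$ on $\cX$ we get a bounded function
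\[
n_\varphi(h)=\sum_x m(x)\varphi(x),
\]
where $x$ runs over the isolated points of $\Phi^{-1}(h)$ of area at most 1. It vanishes outside $S_{R_0}$.

\begin{lemma}\label{lem:generic}
There is an open set $U\subset\R^{6g}$, of full measure for both $dh$ and $\lambda$, with the following properties. For $h\in U$, all points of $\Phi^{-1}(h)$ of area at most $1$ are isolated in $\Phi^{-1}(h)$. Every $n_\varphi$ is continuous on $U$.
\end{lemma}
\begin{proof}
For separating nodes we replace $\tau_e$ by the coordinates $(|t_e|,\Im\tau_e)$, and we let $\overline\cX$ be the closure of $\cX$ in the resulting Euclidean spaces. Separating nodes do not contribute to the sum in \eqref{eq:periods}. So the complex periods, $\Phi$ and $\Area$ extend continuously to $\overline\cX$. The action of $\SO(3,\C)$ extends too. The relations \eqref{eq:goursat} persist, as they involve only the complex periods.

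Let $Y\subset\overline\cX\smallsetminus\{c=0\}$ be definable and $\SO(3,\C)$-invariant, and let $Y^0=Y\cap\{\mu\circ\Phi=0\}$. By \eqref{eq:goursat}, the map $Y^0\times\R^3\to Y$, $(y,\xi)\mapsto e^{i\xi}y$, has discrete fibres. Hence
\begin{equation}\label{eq:codim}
\dim Y^0\leq\dim Y-3 .
\end{equation}

Let $\cX'$ be the set of points near which $\overline\cX$ equals $\cX$, is a $C^1$ manifold of dimension $6g$, and has $m$ constant. Its complement in $\overline\cX$ is invariant, and has dimension less than $6g$ by Lemma \ref{lem:dim}. Let $Z\subset\overline\cX$ be the union of this complement, of $\{\Area=1\}$, and of the critical points of $\Phi$ on $\cX'$. It is closed.

The set $\Phi(Z)$ is null for $dh$, by dimension and by Sard's theorem. It is also null for $\lambda$. For the first two parts of $Z$ this follows from \eqref{eq:codim} and rescaling. For the third, the balanced locus of $\cX'$ is a manifold of dimension $6g-3$ whose tangent spaces contain $\ker d\Phi$, so Sard's theorem applies to the restriction of $\Phi$.

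Let $W=\{h\mid a(\gamma)\neq0\text{ for all }\gamma\in\Gamma\}$. It has full measure for both measures. Indeed, the part of $\{\mu=0\}$ where $a$ has rank at most 2 has dimension $5g-1<6g-3$, and the rest is a vector bundle over the matrices $a$ of rank 3. By \eqref{eq:area}, on $\{\Area\leq1\}$ we have $|c|\lesssim1$ and $\ell_e\lesssim|a(\gamma_e)|^{-2}$ for non-separating $e$. Thus the restriction of $\Phi$ to $\overline\cX\cap\{\Area\leq1\}$ is proper over $W$. It follows that $U=W\smallsetminus\Phi(Z\cap\{\Area\leq1\})$ is open, and that this restriction is a finite covering over $U$.
\end{proof}

An automorphism of $(C,\omega)$ acts freely on $C$, so by Lemma \ref{lem:dim} the pairs with automorphisms form an invariant subset of real dimension less than $6g$. Hence they are negligible for $\nu$ and, by \eqref{eq:codim}, for $\nu^0$. For $\varphi$ pulled back from $\cP_g$, the change of variables formula gives
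\begin{equation}\label{eq:change}
\int n_\varphi\,dh=\int_{\{\Area\leq1\}}\varphi\,d\nu,\qquad\int n_\varphi\,d\lambda=\int_{\{\Area\leq1\}}\varphi\,d\nu^0
\end{equation}
whenever $\varphi\geq0$ or the volumes are finite.

\section{Examples}\label{sec:ex}

This section provides the points at which $\Phi$ is a local diffeomorphism. Those used in \cite{Pi,BP} need not be balanced, so we construct others.

Consider the manifold of all triples of holomorphic 1-forms on the curves near $C$. On it, $Q=\omega\cdot\omega$ is a section of the bundle with fibre $H^0(K^2)$. We call $(C,\omega)\in\cP_g$ \emph{regular} if $(dQ,d\Phi)$ is injective there. It is then bijective, as source and target have real dimension $12g-6$. Equivalently, $dQ$ is onto and $\Phi$ is a local diffeomorphism on $\{Q=0\}$.

The next criterion rests on a theorem of Montiel and Ros \cite{MR}, of which we include a short proof. The link between periods and Jacobi fields is that of \cite{Pi}; see also \cite{ES}.

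\begin{lemma}\label{lem:MR}
If all branch values of the Gauss map lie on a great circle, then $(C,\omega)$ is regular.
\end{lemma}
\begin{proof}
Let $u$ be a Jacobi field, that is, $\Delta u+|\nabla N|^2u=0$. The preimage of the circle cuts $C$ into pieces, each mapped isomorphically onto an open hemisphere. On each piece we test the equation against the linear function vanishing on the circle. This shows that $u$ has mean zero on the boundary of that hemisphere.

For such a function on a hemisphere, $\int(|\nabla u|^2-2u^2)\geq0$, with equality only if $u$ is linear. Indeed, its rotationally symmetric part vanishes on the boundary, and the first Dirichlet eigenvalue is 2. The remaining part is orthogonal to the constants, and the first non-zero Neumann eigenvalue is 2. These integrals add up to zero over the pieces. So $u$ is a linear function of $N$ on each piece, and by analyticity on all of $C$.

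A vector in the kernel of $(dQ,d\Phi)$ changes $\Re\omega$ by an exact form $dV$, and keeps $\Re\int\omega$ harmonic and conformal to first order. Hence $V\cdot N$ is a Jacobi field. After subtracting a constant, $V$ is tangent to the surface, so the deformation is a reparametrization and the vector is zero.
\end{proof}

\begin{example}[$g=3$ and $g=5$]\label{ex:base}
Let $C$ be the curve $y^2=P(z)$, and let $\omega=(1-G^2,i(1+G^2),2G)\,dz/y$, where
\begin{align*}
G&=z,& P&=(z^2-2)(z^2-\tfrac12)(z^2-3)(z^2-\tfrac13)&&\text{if }g=3,\\
G&=z^2,& P&=(z^4-1)(z^4-2)(z^4-\tfrac12)&&\text{if }g=5 .
\end{align*}
These are points of $\cP_g$ with $h^0(\cL)=2$ and $3$, respectively. The branch values of $G$ lie in $\R\cup\{\infty\}$, so both are regular. The area form is $(1+|G|^2)^2|P|^{-1}|dz|^2$. It is invariant under $z\mapsto1/z$, and under $z\mapsto-z$ if $g=3$, or $z\mapsto iz$ if $g=5$. These maps act on $N$ by half-turns about two orthogonal axes. Thus $\mu=\int N\,dA=0$, and both pairs are balanced.
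\end{example}

We now add a handle by opening a node, a method used in \cite{Tr} in a different limit.

\begin{proposition}\label{prop:handle}
If $\cP_{g-1}$ has a regular balanced point, then so does $\cP_g$, with the same parity and with no larger value of $h^0(\cL)$.
\end{proposition}
\begin{proof}
Let $(C,\omega)$ be the given point, and let $\mathrm{II}$ be its second fundamental form. Choose a ramification point $p_2$ of $G$, so that $\mathrm{II}_{p_2}=0$. Choose $p_1$ such that
\[
w=N(p_1)\times N(p_2)\neq0\qquad\text{and}\qquad\mathrm{II}_{p_1}(w,w)\neq0 .
\]
If there were no such point, the regular level curves of the height in the direction $N(p_2)$ would be asymptotic, hence straight. By Catalan's theorem the surface would lie on a helicoid, which has no flat point.

Identify $p_1$ with $p_2$, and consider all triples over the Kuranishi space of the resulting nodal curve. We use \eqref{eq:neck} and drop the index $e$. At the point defined by $\omega$ we have $t=0$ and $r=0$. There $n_1=n_1(0)$ and $n_2=n_2(0)$ are the values of $\omega$ at $p_1$ and $p_2$. They are independent null vectors, so $n_1\cdot n_2\neq0$.

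The differential $dQ$ is onto at this point. Variations with $t=r=0$ give all of $H^0(K_C^2)$, by regularity. A variation $\dot r$ gives simple poles at $p_1,p_2$ with coefficients proportional to $\dot r\cdot n_1$ and $\dot r\cdot n_2$. A variation of $t$ gives a double pole, by \eqref{eq:biresidue}.

Thus $Z=\{Q=0\}$ is smooth of dimension $3g$ near our point. It contains the smooth hypersurface $Z_0=Z\cap\{t=0,\ r=0\}$, which parametrizes nearby points of $\cP_{g-1}$ with two marked points. Take coordinates $(y,s)\in Z_0\times\C$ on $Z$, and let $(y_0,0)$ be our point. The description of $dQ$ and \eqref{eq:biresidue} give
\[
r=s\,k(y)+O(s^2),\qquad t=s^2\cdot(\text{unit}),
\]
where $k(y)$ is a non-zero multiple of $n_1\times n_2$.

The vectors $k,n_1,n_2$ are independent. So for small $s\neq0$ the triple \eqref{eq:neck} has no zeros with $|z|$ and $|z'|$ small, and by continuity it has none elsewhere. Hence $(y,s)$ defines a point of $\cP_g$. Off the neck its spin structure is that of $C$. The vanishing cycle bounds a disc in $C$, so the quadratic form vanishes on it and the Arf invariant is unchanged. The fibre of $Z$ over the nodal curve has dimension $2h^0(C,\cL)$ at our point. By semicontinuity of fibre dimension, $h^0$ does not increase.

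\begin{claim}
The point $(y,s)$ is regular for all $y$ near $y_0$ and all small $s\neq0$ on a suitable ray.
\end{claim}
\begin{proof}[Proof of the Claim]
Let $\alpha_g$ be the vanishing cycle, and write $\Phi=(\Phi',a_g)$, with $a_g=\Re(2\pi i r)$. Let $\Phi_0(y)\in\R^{6g-3}$ consist of the real periods in genus $g-1$ and of the real part of the integral between the marked points. By \eqref{eq:periods},
\[
\partial_y\Phi'=d\Phi_0+O(|s\log s|),\qquad\partial_s\Phi'=O(|\log s|).
\]
The map $\Phi_0$ is a submersion. Its kernel is spanned by the vector $v$ which fixes the surface and moves both points with velocity $w$.

Let $\mathbf e(y)$ be the unit vector along $N(p_1)+N(p_2)$. We have $N(p_j)\times n_j=i\,n_j$, and therefore $\mathbf e\cdot k=0$. The vectors $\Re k$ and $\Im k$ are independent, since otherwise one real vector would be normal to both tangent planes. So they span $\mathbf e^\perp$. At $y_0$, the derivative of $N(p_1)+N(p_2)$ along $v$ has product $-\mathrm{II}_{p_1}(w,w)\neq0$ with the vector $w\in\mathbf e^\perp$. Hence $d\mathbf e(v)\neq0$, and
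\[
\mathbf e\cdot dk(v)=-d\mathbf e(v)\cdot k\neq0 .
\]
We choose a ray on which $is\,\mathbf e\cdot dk(v)$ is real at $y_0$.

Suppose that $(\dot y,\dot s)\neq0$ lies in $\ker d\Phi$. Then
\[
\Re 2\pi i\big(\dot s\,k+s\,dk(\dot y)\big)=O(|s||\dot s|+|s|^2|\dot y|),
\]
which gives $\dot s=O(|s||\dot y|)$. Hence $d\Phi_0(\dot y)=O(|s\log s||\dot y|)$, and after rescaling $\dot y=v+o(1)$. Taking the product of the last display with $\mathbf e$, we get $\Re(is\,\mathbf e\cdot dk(v))=o(|s|)$, uniformly in $y$. This contradicts the choice of the ray.
\end{proof}

Finally, as $s\to0$ the map $y\mapsto\mu(\Phi(y,s))$ converges uniformly to the corresponding map in genus $g-1$. The latter is a submersion vanishing at $y_0$. By Brouwer's theorem, for small $s$ there is $y$ near $y_0$ with $(y,s)$ balanced.
\end{proof}

\begin{corollary}\label{cor:positive}
There is a regular balanced point with $h^0(\cL)=2$ for every $g\geq3$, and one with $h^0(\cL)=3$ for every $g\geq5$. Hence $v_g>0$ and $w_g^{\rm even}>0$ for $g\geq3$, and $w_g^{\rm odd}>0$ for $g\geq5$.
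\end{corollary}

\section{Lattice points}\label{sec:lattice}

In this section we choose coordinates in which $\Lambda=\Z^3$. Products and angles refer to these coordinates. The only exception is the definition of $S_R$, which still uses the flat metric of $T$. We put $V_\kappa=\{h\in\Z^{6g}\mid\mu(h)=\kappa\}$ and assume $R\geq2$.

We use a standard fact from the geometry of numbers \cite{Ca}. A symmetric convex body $B$ contains $\gtrsim\vol(B)/\operatorname{covol}(L)$ points of a lattice $L$. If these points span the space, their number is also $\lesssim\vol(B)/\operatorname{covol}(L)$.

\subsection{Cross products of integer vectors}
For $u=(u_1,\dots,u_k)\in(\Z^3)^k$ of rank at least 2, let
\[
M_u\colon\R^{3k}\to\R^3,\quad w\mapsto\sum u_i\times w_i,\qquad D(u)=[\Z^3:M_u(\Z^{3k})].
\]
By the Smith normal form, $D(u)$ is the gcd of the entries of $u$ times the gcd of its $2\times2$ minors. If no $u_i$ is zero, we also put $\theta(u)=\max_i\sin\angle(u_1,u_i)$.

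\begin{lemma}\label{lem:values}
Let $k\in\{2,3\}$, and let $u_1,\dots,u_k$ be independent, of length $O(R)$. Let $B\subset\R^{3k}$ be a symmetric convex body containing $B_R$. Then $M_u$ takes $\gtrsim\vol(M_uB)/D(u)$ values on the integer points of a bounded dilate of $B$.
\end{lemma}
\begin{proof}
The kernel of $M_u$ has dimension $3k-3=k(k+1)/2$. So it consists of the vectors $w_i=\sum_jc_{ij}u_j$ with $(c_{ij})$ symmetric, and it is spanned by integer vectors of length $O(R)$. Hence each point of $M_uB\cap M_u(\Z^{3k})$ is the image of an integer point within distance $O(R)$ of $B$.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $1\leq s_1\leq s_2\leq s_3$.
\begin{itemize}
\item[(i)] There are $O(s_1^2s_2^2H)$ independent pairs with $|u_i|\lesssim s_i$ whose primitive normal vector has length at most $H$.
\item[(ii)] The sum of $D/\theta$ over the independent pairs with $|u_i|\asymp s_i$ is $O(s_1^3s_2^3\log^2(2s_2))$.
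\item[(iii)] The sum of $(D/\theta)^{5/4}$ over the independent triples with $|u_i|\asymp s_i$ is $O(s_1^3s_2^3s_3^3)$.
\end{itemize}
\end{lemma}
\begin{proof}
There are $O(s^2H^2)$ pairs of non-zero orthogonal integer vectors of lengths at most $s$ and $H$. To see this, assume $s\leq H$ by symmetry. A primitive vector $u$ with $|u|\leq s$ has $O(s/|u|)$ multiples in range. The lattice $u^\perp\cap\Z^3$ has covolume $|u|$ and contains two independent vectors of length at most $|u|$, so it has $O(H^2/|u|)$ points in range. Summing over $u$ gives the bound.

Given $u_1$ and a primitive normal of length $\asymp H$, there are $O(s_2^2/H)$ choices for an independent $u_2$. Summing over dyadic $H$ gives (i). If $d$ is the gcd of the entries of $u_1$, then $D/\theta\lesssim ds_1s_2/H$. So for given $d$ and dyadic $H\lesssim s_1s_2$, the sum in (ii) is
\[
\lesssim\Big(\frac{s_1}d\Big)^2H^2\cdot\frac{s_2^2}H\cdot\frac{ds_1s_2}H=\frac{s_1^3s_2^3}d .
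\]
Summing over $d$ and $H$ gives (ii).

For (iii), we first count the independent pairs with $n\mid u_1\times u_2$ and $|u_1\times u_2|\lesssim\theta s_1s_2$. One of their minors has a value $j\neq0$. For given $j$, the four entries of that minor can be chosen in $O(s_1s_2\sum_{e\mid j}1/e)$ ways. Indeed, the first column is $e$ times a primitive vector $v$, with $e\mid j$, and the second column then has $O(s_2/|v|)$ values. The two other entries have $O(s_1s_2)$ values. Summing over the multiples $j$ of $n$ with $0<|j|\lesssim\theta s_1s_2$, we find $O(s_1^3s_2^3\,\theta\,n^{-1/2})$ pairs. If the entries of the pair have gcd $d$, we apply this to $(u_1/d,u_2/d)$ and to $n/\gcd(n,d^2)$. We find $O(s_1^3s_2^3\,\theta\,d^{-5}n^{-1/2})$ pairs.

Now let $n$ be the gcd of the $2\times 2$ minors of a triple $u$ with $\theta(u)\asymp\theta$. All three vectors lie in the lattice $\{y\mid y\times u_1\equiv y\times u_2\equiv0\bmod n\}$. Its index is at least $n^2/d^2$, since $\Z u_1+\Z u_2$ contains $d$ times a primitive vector. They also lie in a cylinder about $\R u_1$ of length $O(s_3)$ and radius $O(\theta s_3)$. As they are independent, a given pair has $O(s_3^3\theta^2d^2/n^2)$ completions $u_3$. Finally $D(u)\leq dn$. So the sum in (iii) is
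\[
\lesssim s_1^3s_2^3s_3^3\sum_{d,n\geq1}\ \sum_{\theta\leq1\text{ dyadic}}\Big(\frac{dn}\theta\Big)^{5/4}\frac{\theta^3}{d^3n^{5/2}}\lesssim s_1^3s_2^3s_3^3 .\qedhere
\]
\end{proof}

\subsection{No escape of mass}

\begin{proposition}\label{prop:escape}
Let $(V,d)$ be either $(\Z^{6g},6g)$ or $(V_\kappa,6g-6)$. Then $\#(V\cap S_R)\lesssim R^d$. Moreover, for every $\varepsilon>0$ there are $\eta,L>0$ such that the following hold for large $R$.
\begin{itemize}
\item[(i)] If $E\subset\Z^{3g}$ has at most $\eta R^{3g}$ elements, then at most $\varepsilon R^d$ points of $V\cap S_R$ have $a\in E$.
\item[(ii)] At most $\varepsilon R^d$ points of $V\cap S_R$ have norm at least $LR$.
\end{itemize}
\end{proposition}
\begin{proof}
There are $O(R^{3g})=o(R^d)$ points with $a=0$, so assume $a\neq0$. By the choice of $\Gamma$, the $\gamma\in\Gamma$ with $a(\gamma)\neq0$ span $\R^g$. We choose among them a basis $\gamma^1,\dots,\gamma^g$, each time minimizing $|a(\gamma^j)|$ outside the span $W_{j-1}$ of the previous vectors. This is the ordering used in power counting for Feynman integrals.

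The vectors $u_j=a(\gamma^j)$ determine $a$. We divide the values of $a$ into \emph{blocks}, according to the basis and to the powers of two $s_j\asymp|u_j|$. Then $1\leq s_1\leq\dots\leq s_g\lesssim R$, and a block has $O(\prod s_j^3)$ elements.

\begin{claim}\label{claim:vol}
$\displaystyle\vol\cK(a)\lesssim R^{6g}\,\frac{s_1}R\,\prod_{j}s_j^{-3}$.
\end{claim}
\begin{proof}[Proof of the Claim]
The body $\cK(a)$ lies in a Minkowski sum of segments. We take $3g$ segments of length $O(R)$ and, for each disc, two segments of length $O(R^2/|a(\gamma)|)$ in directions $\gamma\otimes v$ with $v\perp a(\gamma)$. The volume of this sum is bounded, up to a constant, by the largest product of the lengths of $3g$ independent segments.

Every direction $\gamma\otimes v$ is orthogonal to $a$, whereas $W_j\otimes\R^3$ is not. So an independent family contains at most $3j-1$ segments from discs with $\gamma\in W_j$. Discs with $\gamma\notin W_{j-1}$ have radius $O(R^2/s_j)$. Since $R/s_1\geq\dots\geq R/s_g\gtrsim1$, the product is $\lesssim R^{3g}(R/s_1)^2\prod_{j\geq2}(R/s_j)^3$.
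\end{proof}

For $V=\Z^{6g}$, each $a$ contributes $O(\vol\cK(a))$ points. So a block contributes $O(R^ds_1/R)$.

Now let $V=V_\kappa$, and suppose that $a$ has rank $k\geq2$. Let $u$ be an independent $k$-tuple taken from $u_1,\dots,u_g$ and starting with $u_1$. Let $B$ be the product of the bodies $B_R+\Delta_{\gamma^j}$ over the chosen indices. The map $w\mapsto\sum\gamma^j\otimes w_j$ sends $B$ into a bounded dilate of $\cK(a)$, and its composition with $M_a$ is $M_u$. Each set $u_j\times\Delta_{\gamma^j}$ contains a disc of radius $\gtrsim R^2$ normal to $u_j$. Hence $\vol(M_uB)\gtrsim R^6\theta(u)$.

By Lemma \ref{lem:values}, a bounded dilate of $\cK(a)$ contains $\gtrsim R^6\theta(u)/D(u)$ integer points with distinct images under $M_a$. Their sums with the solutions $b\in\cK(a)$ of $M_ab=\kappa$ are all distinct, and they lie in a bounded dilate of $\cK(a)$. Therefore
\begin{equation}\label{eq:fibre}
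\#\{b\mid(a,b)\in V_\kappa\cap S_R\}\lesssim R^{6g-6}\,\frac{s_1}R\,\frac{D(u)}{\theta(u)}\prod_js_j^{-3}.
\end{equation}
By Lemma \ref{lem:moments}(iii), the elements of rank 3 in a block again contribute $O(R^ds_1/R)$.

The elements of lower rank are negligible. In rank 2, since $g\geq3$, some $u_j$ outside the pair $u$ lies in the plane of $u$, and so has only $O(s_j^2)$ values. By Lemma \ref{lem:moments}(ii), each of the $O(\log^gR)$ blocks contributes $O(R^{d-1}\log^2R)$.

In rank 1, write $u_j=m_ju_0$ with $u_0$ primitive, and $b=\sum\gamma^j\otimes w_j$. The $w_j$ lie in a fixed lattice. All discs lie in the plane $u_0^\perp$, and each $\gamma$ with $a(\gamma)\neq0$ is a combination of those $\gamma^j$ for which $|u_j|\leq|a(\gamma)|$. So $w_j$ is within $O(R)$ of a disc of radius $O(R^2/|u_j|)$ in that plane, and it has $O(R^5/|u_j|^2)$ values. Given $w_2,\dots,w_g$, the equation $\sum u_j\times w_j=\kappa$ leaves $O(R/|u_0|)$ values for $w_1$. As $|m_1|\leq|m_2m_3|^{1/2}$, the total is
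\[
\lesssim R^{5g-4}\sum_{u_0}|u_0|^{1-2g}\sum_{m_2,\dots,m_g\neq0}|m_2m_3|^{1/2}\prod_{j\geq2}m_j^{-2}\lesssim R^{5g-4}=o(R^d).
\]

For either $V$, there are $O((1+|\log(R/s_1)|)^{g-1})$ blocks with a given $s_1$. So the total is $O(R^d)$, and the blocks with $s_1\leq R/L$ contribute $O(L^{-1/2}R^d)+o(R^d)$. This proves (ii), because $|h|\lesssim R^2/s_1$. There are $O_L(1)$ other blocks. In them the points with $a\in E$ contribute $O_L(\eta^{1/5}R^d)+o(R^d)$, by Claim \ref{claim:vol} in the first case, and by \eqref{eq:fibre}, Lemma \ref{lem:moments}(iii) and H\"older's inequality in the second. This proves (i).
\end{proof}

\subsection{Equidistribution in a homology class}
Let $\Omega$ be a subset, of proportion $\rho$, of the surjective solutions of $\mu(h)\equiv\kappa$ modulo 2. Let $V_\kappa^\Omega$ be the set of surjective $h\in V_\kappa$ whose reduction lies in $\Omega$.

\begin{proposition}\label{prop:main}
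Let $F$ be a bounded function on $\R^{6g}$ with bounded support, continuous at $\lambda$-almost every point. Then
\[
\lim_{R\to\infty}R^{6-6g}\sum_{h\in V_\kappa^\Omega}F(h/R)=\rho\prod_p\sigma_p\int F\,d\lambda .
\]
\end{proposition}
\begin{proof}
Every ball lies in some $S_R$. So by Proposition \ref{prop:escape}(i), any set of values of $a$ of small density can be discarded at the cost of a small error. In particular we may cut off a neighbourhood of the matrices of rank at most 2. By the usual approximation from above and below, we may then assume that $F$ is smooth, with compact support in $\{\operatorname{rank}a=3\}$. Put $F^\flat(a)=\int F(a,b)\,\delta(M_ab)\,db$, so that $\int F^\flat da=\int F\,d\lambda$.

The lattice $L_a=\ker M_a\cap\Z^{3g}$ has rank $3g-3$ and covolume $\det(M_aM_a^t)^{1/2}/D(a)$.

\begin{claim}\label{claim:short}
Fix $\varepsilon>0$. For all but $o(R^{3g})$ of the integer $a$ of rank $3$ with $|a|\lesssim R$, the space $\ker M_a$ is spanned by vectors of $L_a$ of length at most $\varepsilon R$.
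\end{claim}
\begin{proof}[Proof of the Claim]
Suppose this fails for $a$. By Mahler's transference theorem \cite{Ca}, the dual of $L_a$ has a non-zero vector of length $O(1/\varepsilon R)$. So there is $n\in\Z^{3g}$ at a positive distance $O(1/\varepsilon R)$ from the space $(\ker M_a)^\perp=\{(\xi\times a_i)_i\mid\xi\in\R^3\}$. Consider the symmetric matrix
\[
H_{ij}=a_i\cdot n_j+a_j\cdot n_i .
\]
As a linear function of $n$ it vanishes exactly on that space, because $a$ has rank 3. Hence $H$ is a non-zero integer matrix of size $O(1/\varepsilon)$.

Fix one of these finitely many matrices, and three indices on which its principal submatrix $H'$ is non-zero. Let $a'$ be the corresponding $3\times3$ submatrix of $a$. For every prime $p$, the relation $a'v\equiv0$ implies $v^tH'v\equiv0\pmod p$. For large $p$ this excludes a proportion $\gtrsim1/p$ of the matrices $a'$ modulo $p$, namely those of rank 2 whose kernel is off the conic of $H'$. Since $\sum1/p$ diverges, the remaining $a$ have density zero.
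\end{proof}

Fix a large integer $P$. Let $k$ be the product of the primes $p\leq P$, and let $K=k^{P+1}$. Call $h$ \emph{admissible} if it is surjective modulo these primes and reduces to $\Omega$ modulo 2. Set
\[
\varpi(a)=K^{3-3g}\,\#\{b\bmod K\mid(a,b)\text{ is admissible and }M_ab\equiv\kappa\bmod K\}.
\]
This function is periodic, and $\varpi(a)\leq D(a)$. By Lemma \ref{lem:orbits}(i) and Hensel's lemma, its mean is $\rho\prod_{p\leq P}\sigma_p$.

Suppose that $D(a)\leq P$. Then $K\Z^3\subset kM_a(\Z^{3g})$. So a class $b_0$ modulo $k$ contains a solution of $M_ab=\kappa$ if and only if it contains a solution modulo $K$. In that case the former solutions form a coset of $kL_a$, and the number of the latter is $K^{3g-3}D(a)/k^{3g-3}$. If $a$ also satisfies Claim \ref{claim:short}, we compare the sum over each coset with an integral and obtain
\[
\sum_{b}F(a/R,b/R)=R^{3g-6}\big(\varpi(a)F^\flat(a/R)+O_{P,F}(\varepsilon+1/R)\big),
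\]
where $(a,b)$ runs over the admissible points of $V_\kappa$.

By Lemma \ref{lem:moments}(iii), $D(a)^{5/4}$ has bounded mean on the $a$ of rank 3 with $|a|\lesssim R$. So the $a$ with $D(a)>P$ have small density, and their contribution to either side, summed and divided by $R^{6g-6}$, is small for large $P$. We now sum over $a$ and let $R\to\infty$, $\varepsilon\to0$ and $P\to\infty$, in this order. This gives the stated limit, with admissible points in place of $V_\kappa^\Omega$.

It remains to discard the $h\in V_\kappa$ with $|h|\lesssim R$ that fail to be surjective modulo some $p>P$. By Lemma \ref{lem:moments}(i), we may assume that $a_2,a_3$ are independent with a primitive normal of length at least $\eta R^2$, where $\eta$ is small but fixed. Then the pair $u=(a_2,a_3)$ has $D(u)\lesssim_\eta1$ and $\vol(M_uB_R)\gtrsim_\eta R^6$. By Lemma \ref{lem:values} and the argument for \eqref{eq:fibre}, the other $6g-6$ coordinates of $h$ determine $(b_2,b_3)$ up to $O_\eta(1)$ choices.

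Among those coordinates, both $\det(a_1,a_2,a_3)$ and $\det(b_1,a_2,a_3)$ are divisible by $p$. Ekedahl's sieve \cite{Ek,Po} says that the integer points at which two coprime polynomials have a common prime factor $p>P$ have upper density tending to $0$ as $P\to\infty$. This concludes the proof.
\end{proof}

\section{Triply periodic minimal surfaces}\label{sec:proofs}

We now combine the previous sections. Throughout, $R=\sqrt A$.

\begin{proof}[Proof of Theorem \ref{thm:all} and of the first part of Theorem \ref{thm:equi}]
Let $\varphi$ be as in Theorem \ref{thm:equi}. A point of $\cP_g(T)$ is isolated if and only if its preimages in $\cX$ are isolated in their fibres of $\Phi$. The weights $m$ of these preimages add up to 1. By rescaling, the sum of $\varphi$ over the isolated surfaces of area at most $A$ is therefore
\begin{equation}\label{eq:sum}
\sum_{h\in\Lambda^{2g}}n_\varphi(h/R).
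\end{equation}

Let $0\leq\chi\leq1$ be continuous, with compact support, and equal to 1 on a large ball. By Lemma \ref{lem:generic} the function $\chi n_\varphi$ is Riemann integrable, so
\[
R^{-6g}\sum_{h\in\Lambda^{2g}}(\chi n_\varphi)(h/R)\longrightarrow\vol(T)^{-2g}\int\chi n_\varphi\,dh .
\]
By Lemma \ref{lem:shape} and Proposition \ref{prop:escape}, the left side is bounded independently of $\chi$. Taking $\varphi=1$ and using \eqref{eq:change}, we get $v_g<\infty$. By Proposition \ref{prop:escape}(ii), the contribution of $(1-\chi)n_\varphi$ is small when the ball is large. Hence \eqref{eq:sum} equals
\[
\Big(\vol(T)^{-2g}\int_{\{\Area\leq1\}}\varphi\,d\nu+o(1)\Big)R^{6g}.
\]

Any other component of $\cP_g(T)\cap\{\Area\leq A\}$ contains the image of a component of $\Phi^{-1}(h)\cap\{\Area\leq A\}$, for some $h\in\Lambda^{2g}$ with $h/R\in S_{R_0}\smallsetminus U$. Each such $h$ accounts for at most $M$ components. The complement of $U$ is closed and null, so the same argument shows that there are $o(R^{6g})$ such $h$. Finally, $v_g>0$ by Corollary \ref{cor:positive}.
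\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class} and of the second part of Theorem \ref{thm:equi}]
We have seen that $\cP_g^{\rm odd}$ is empty for $g\leq4$. In the other cases $w_g^\epsilon>0$ by Corollary \ref{cor:positive}.

The chosen symplectic bases identify the spin structure of a point of $\cX$ with a quadratic form on $\F_2^{2g}$, and this form is locally constant. For each form $q$ of parity $\epsilon$, let $\varphi_q$ equal $\varphi$ where the form is $q$, and $0$ elsewhere. Let $\Omega_q$ be the set of $h$ modulo 2 such that $(h,q)$ lies in the orbit of $(f_*\bmod 2,q_f)$.

The group $\Sp(2g,\F_2)$ is transitive both on the forms of parity $\epsilon$ and on the surjective solutions of $\mu\equiv\kappa$. Counting this orbit in two ways and using Lemma \ref{lem:orbits}, we see that every $\Omega_q$ has proportion $\rho(f)$. By the same lemma, the sum of $\varphi$ over the isolated surfaces of area at most $A$ in the class of $f$ is
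\[
\sum_q\ \sum_{h\in V_\kappa^{\Omega_q}}n_{\varphi_q}(h/R).
\]

By Lemma \ref{lem:generic}, Proposition \ref{prop:main} applies to $\chi n_{\varphi_q}$. The linear change of coordinates from $\Z^3$ to $\Lambda$ multiplies $dh$ by $\vol(T)^{2g}$. It acts on $\mu$ through its cofactor matrix, of determinant $\vol(T)^2$. So it multiplies $\lambda$ by $\vol(T)^{2g-2}$. We remove $\chi$ as before, now using Proposition \ref{prop:escape} for $V_\kappa$. We obtain that $w_g^\epsilon<\infty$ and that the sum equals
\[
\Big(\frac{\rho(f)\prod_p\sigma_p}{\vol(T)^{2g-2}}\int_{\cP_g^\epsilon\cap\{\Area\leq1\}}\varphi\,d\nu^0+o(1)\Big)R^{6g-6}.
\]
By Lemma \ref{lem:orbits}(i), $\prod_p\sigma_p$ is the Euler product in the statement.

The complement of $U$ is also $\lambda$-null. So Propositions \ref{prop:escape} and \ref{prop:main} show that only $o(R^{6g-6})$ surjective $h\in V_\kappa$ have $h/R\in S_{R_0}\smallsetminus U$. This bounds the number of the remaining components.
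\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
Let $\mathcal{Z}$ be the smooth locus, as an orbifold, of the irreducible component of $\cP_g$ through the even point of Corollary \ref{cor:positive}. It has dimension $3g$, and $h^0(\cL)=2$ at that point. So its image in $\cM_g$ has dimension $3g-4$. This image is dense in $\cM_g^1$, which is an irreducible divisor \cite{Te2}.

The locus $\mathcal{Z}$ is connected and $\SO(3,\C)$-invariant. By Lemma \ref{lem:goursat}, its balanced locus $\mathcal{Z}^0$ is a connected real analytic suborbifold with the same image in $\cM_g$. The Jacobian of $\Phi$ is non-zero at one point of $\mathcal{Z}^0$, hence on a dense open subset of it. Thus $\mathcal{Z}^0$ lies in the support of $\nu^0$, and the assertion follows from Theorem \ref{thm:equi}.
\end{proof}

\end{document}
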